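\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Av}{\mathbf{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tu}{\tilde u}

\begin{document}

\title[Blow-up for the modified Benjamin--Ono equation]{Nonpositive energy forces finite time blow-up for the modified Benjamin--Ono equation near the critical mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Modified Benjamin--Ono equation, $L^2$-critical, finite time blow-up, embedded eigenvalues, mass quantization}
\subjclass[2020]{Primary 35Q53; Secondary 35B40, 35B44}

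\begin{abstract}
We study the $L^2$-critical modified Benjamin--Ono equation $u_t+(u^3-|\partial_x|u)_x=0$ in the energy space $H^{1/2}(\R)$. We prove that every solution with nonpositive energy and with mass slightly above that of the ground state blows up in finite time, in both time directions. No symmetry, decay or extra regularity is assumed, and for negative energy we obtain a sharp bound on the lifespan. We also describe all finite time singularities in this mass range, for any sign of the energy: the profile is the ground state, the rest of the solution converges strongly in $L^2$, and both the self-similar and the log-log rates are impossible. The key point is that the linearized flow has no nonzero embedded eigenvalue. Although the ground state is not explicit, we prove this without computer assistance.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
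This paper concerns real valued solutions of the modified Benjamin--Ono equation
\begin{equation}\label{CP}
\begin{cases}
u_t+(u^3-Du)_x=0,\quad (t,x)\in\R\times\R,\\
u(0)=u_0\in H^{1/2}(\R),
\end{cases}
\end{equation}
where $D$ is the Fourier multiplier with symbol $|\xi|$. It is the case $\beta=1$ of the $L^2$-critical family
\begin{equation}\label{gBO}
u_t+(|u|^{2\beta}u-D^\beta u)_x=0,\qquad 1\le\beta\le2,
\end{equation}
whose other endpoint is the critical gKdV equation. The flow of \eqref{CP} preserves the mass and the energy,
$$M(u)=\int u^2,\qquad E(u)=\frac12\int|D^{1/2}u|^2-\frac14\int u^4 .$$
If $u$ is a solution, then so are its translates, $-u$, $u(-t,-x)$ and $\lambda^{-1/2}u(t/\lambda^2,x/\lambda)$.

Kenig and Takaoka \cite{KT} proved local well-posedness in $H^\sigma$ for every $\sigma\ge\frac12$, with a locally Lipschitz flow and a time of existence depending only on $\|u_0\|_{H^{1/2}}$. We write $[0,T)$ for the maximal forward interval of existence. If $T<\infty$, then
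\begin{equation}\label{crit}
\lim_{t\to T}\|D^{1/2}u(t)\|_{L^2}=+\infty .
\end{equation}

The solitary waves are generated by $Q(x-t)$, where the \emph{ground state} $Q$ is even and positive and solves
\begin{equation}\label{Q}
DQ+Q=Q^3 .
\end{equation}
By \cite{W,FL}, up to multiples, translations and dilations, $Q$ is the only optimizer of
\begin{equation}\label{GN}
\int f^4\le \frac{2}{M(Q)}\|D^{1/2}f\|_{L^2}^2\|f\|_{L^2}^2 .
\end{equation}
Hence solutions with $M(u_0)<M(Q)$ are global. Moreover, the only nonzero solutions with $M(u_0)\le M(Q)$ and $E(u_0)\le0$ are the solitary waves.

\subsection{On the local $L^2$-critical problems}
For the critical Schr\"odinger equation, Merle and Rapha\"el \cite{MR1} showed that negative energy and slightly supercritical mass lead to finite time blow-up in the energy space. In \cite{MR2} they proved that the concentrated mass is quantized.

For the critical gKdV equation, the Liouville theorem of Martel and Merle \cite{MM1} allowed Merle \cite{M} to prove that such data blow up in finite \emph{or infinite} time. The universality of the profile was obtained in \cite{MM2}. Finiteness of the blow-up time was proved in \cite{MM3,MMR} for data which also decay on the right. These works depend on the coercivity of a virial form for the linearized equation, which is checked using the formula for the ground state.

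\subsection{Blow-up results for nonlocal equations}
Lan \cite{Lan} extended the theorem of \cite{MR1} to the critical fractional Schr\"odinger equation on the line, for orders $\beta$ close to $2$. For the half-wave equation, negative energy blow-up was recently obtained by Park \cite{P}, and a log-log upper bound by Kim, Kwon and Park \cite{KKP}. For radial data in higher dimensions, see Nguyen and Dinh \cite{ND}.

Lan \cite{Lan} raised the corresponding question for \eqref{gBO}, where much less is known. Kenig, Martel and Robbiano \cite{KMR} proved blow-up in finite or infinite time for $\beta$ close to $2$, by perturbation from gKdV. For \eqref{CP}, Martel and Pilod \cite{MP} constructed a blow-up solution of mass exactly $M(Q)$, which has positive energy and is unstable. They identified the lack of a virial estimate for the linearized flow as the main obstruction to a general theory. Blow-up above the critical mass is observed numerically \cite{BK,RWY}.

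\subsection{Main results}
Throughout the paper we set
$$\alpha=M(u_0)-M(Q),\qquad E_0=E(u_0).$$

\begin{theorem}[Finite time blow-up]\label{T1}
There are universal constants $\alpha_0,C^*>0$ with the following property. Let $u_0\in H^{1/2}(\R)$ satisfy
$$0<\alpha<\alpha_0,\qquad E_0\le0 .$$
Then the solution of \eqref{CP} blows up in finite time, both forward and backward. If $E_0<0$, then
\begin{equation}\label{life}
T\le C^*\frac{\alpha}{E_0^2}.
\end{equation}
\end{theorem}

The next result makes no assumption on the energy.

\begin{theorem}[Profile, quantization and rate]\label{T2}
Let $u_0\in H^{1/2}(\R)$ satisfy $\alpha<\alpha_0$, and assume $T<\infty$. After possibly replacing $u$ by $-u$, there are $C^1$ functions $\lambda(t)>0$ and $x(t)$, defined for $t$ near $T$, such that the following holds as $t\to T$.
\begin{enumerate}
\item Universality of the profile: $\lambda(t)\to0$ and
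$$\lambda^{1/2}(t)\,u\big(t,\lambda(t)\cdot+x(t)\big)\to Q\quad\text{in }\dot H^{1/2}\cap L^2_{\rm loc}.$$
\item Quantization of the mass: there is $u^*\in L^2$ with $M(u^*)=\alpha$ and
$$u(t)-\frac1{\lambda^{1/2}(t)}Q\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)\to u^*\quad\text{strongly in }L^2 .$$
\item Lower bound on the rate:
\begin{equation}\label{rate}
(T-t)^{1/4}\|D^{1/2}u(t)\|_{L^2}\to\infty,\qquad\int^T\frac{dt}{(T-t)^2\|D^{1/2}u(t)\|_{L^2}^4}<\infty .
\end{equation}
If $\alpha=0$, then $\|D^{1/2}u(t)\|^2_{L^2}\ge \big(C^*E_0(T-t)\big)^{-1}$ for $t$ near $T$.
\end{enumerate}
\end{theorem}

Both theorems rest on the following property of the linearized operator
$$L=D+1-3Q^2 .$$

\begin{theorem}[Spectral property]\label{T3}
Let $\mu\in\R\setminus\{0\}$. If $f\in L^2(\R;\C)$ satisfies $(Lf)'=i\mu f$, then $f=0$.
\end{theorem}

\begin{remark}
The conditions $\alpha<\alpha_0$, $E_0<0$ define an open subset of $H^{1/2}$. It contains $(1+\eta)Q$ for small $\eta>0$, so the solitary waves are unstable by finite time blow-up. For these data we show that $T\sim\eta^{-1}\sim\alpha/E_0^2$. Thus \eqref{life} is sharp. The bound for $\alpha=0$ in Theorem \ref{T2} matches the rate of the solution in \cite{MP}.
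\end{remark}

\begin{remark}
Theorem \ref{T1} settles, for $\beta=1$, the finite time blow-up part of the question in \cite{Lan}. The upper bound on the rate in \cite{Lan}, which is self-similar up to a logarithm, has no analogue here. Indeed, \eqref{rate} rules out $\|D^{1/2}u(t)\|_{L^2}^4\lesssim|\log(T-t)|/(T-t)$.
\end{remark}

\begin{remark}
The proof also gives asymptotic stability in the energy space. A global solution which stays close to $Q$ modulo scaling and translation converges to $Q$ in $L^2_{\rm loc}$, modulo these symmetries; see Lemma \ref{AS}.
\end{remark}

\begin{remark}
The constant $\alpha_0$ comes from compactness arguments and is not explicit. We do not treat large mass or $1<\beta<2$, and we do not determine exact blow-up rates.
\end{remark}

\subsection{Outline of the proof}

\subsubsection{Structure of the ground state}
Equation \eqref{Q} becomes an ordinary differential equation along vertical lines in the complex plane. Amick and Toland \cite{AT} used a reduction of this type for the quadratic equation. Here the ODE cannot be solved, but it shows that $Q$ is a positive superposition of Poisson kernels. This gives accurate bounds on a Hankel operator attached to $L$.

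\subsubsection{The spectral property}
As in \cite{Ma,KM}, we pass to the dual unknown $Lf$. Its virial identity has an indefinite cross term. We combine it with two further commutator identities on the Fourier half-line, using coefficients that depend on $\mu$. The bounds of the previous step make this combination coercive.

\subsubsection{The local virial estimate}
We write $u$ as a rescaled translate of $Q+\e$, and set $ds=dt/\lambda^2$. A Kato type identity \cite{K} at a large spatial scale, used as in \cite{KMM}, controls $\e$ by its part near the soliton. We estimate that part by a Fourier transform in $s$ and Theorem \ref{T3}. For $E_0\le0$ the outcome is
$$\int\N^2(s)\,ds\lesssim\alpha,\qquad \N^2=\int\frac{\e^2}{1+y^2}\,dy .$$

\subsubsection{Proof of Theorems \ref{T1} and \ref{T2}}
For $E_0<0$, energy conservation gives $\lambda|E_0|\lesssim\N$. Since $dt=\lambda^2ds$, this is \eqref{life}. This step explains why no decay is needed: for \eqref{gBO} one would control $\int\lambda^{2\beta}ds$, while $dt=\lambda^{\beta+1}ds$, and the exponents agree when $\beta=1$. The case $E_0=0$ and Theorem \ref{T2} follow from the same estimate and a study of the radiation.

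\subsection{Notations}
We write $\|\cdot\|$ for the $L^2$ norm, $(f,g)=\int_\R fg$, $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $\Lambda f=\frac12f+yf'$ and $M_Q=M(Q)$. For $A>0$ let
$$\rho_A(y)=(1+y^2/A^2)^{-1/2},\qquad \rho=\rho_1,\qquad\Phi_A(y)=A\arctan(y/A),$$
so that $\Phi_A'=\rho_A^2$. The symbol $\delta(\alpha_0)$ denotes a quantity which tends to $0$ with $\alpha_0$.

\section{Structure of the ground state}\label{S2}

We start from known facts, due to \cite{W,FL,KMR} and collected in \cite[Section 2.1]{MP}.

\begin{lemma}\label{known}
\begin{enumerate}
\item $Q$ is smooth, $Q'<0$ on $(0,\infty)$, and $|Q^{(k)}|\lesssim_k\rho^{2+k}$ for all $k\ge0$. Moreover $\|D^{1/2}Q\|^2=M_Q$ and $\int Q^4=2M_Q$.
\item $\ker L={\rm span}\{Q'\}$, $L\Lambda Q=-Q$ and $LQ=-2Q^3$.
\item If $f\in H^{1/2}$ is real and $(f,\Lambda Q)=(f,Q')=0$, then $\|f\|_{H^{1/2}}^2\le C(Lf,f)+C'(f,Q)^2$, for universal $C,C'>0$.
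\end{enumerate}
\end{lemma}

Expanding \eqref{GN} to second order at $Q$ also gives Weinstein's inequality
\begin{equation}\label{Wein}
(Lf,\bar f)\ge0\quad\text{if }(f,Q)=0 .
\end{equation}

\subsection{A representation formula}

\begin{proposition}\label{Poisson}
There is a finite positive measure $\sigma$ on $(0,\infty)$ such that
$$Q(x)=\int\frac{\tau}{x^2+\tau^2}\,d\sigma(\tau),\qquad \hat Q(\xi)=\pi\int e^{-\tau|\xi|}\,d\sigma(\tau).$$
\end{proposition}

\begin{proof}
Let $P(z)=\frac1\pi\int_0^\infty\xi\hat Q(\xi)e^{i\xi z}d\xi$. This function is bounded and holomorphic in the upper half-plane, and smooth up to the real axis. There it equals
$$DQ-iQ'=Q^3-Q-iQ'.$$
Its imaginary part is positive on $(0,\infty)$ and vanishes on the imaginary axis. By the maximum principle, $\Im P>0$ in the first quadrant.

For $x>0$, let $U(x,t)$, $t\geq 0$, be the maximal solution of
$$U_t=U^3-U-P(x+it),\qquad U(x,0)=Q(x).$$
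Write $U=U_1-iU_2$ with $U_1,U_2$ real. Then
\begin{equation}\label{U2}
\partial_tU_2=(3U_1^2-U_2^2-1)U_2+\Im P,
\end{equation}
so $U_2>0$ for $t>0$.

We claim that $U(x,\cdot)$ is global. Otherwise $|U|\to\infty$ as $t$ tends to some finite $t_0$. Then $(U^{-2})_t\to-2$, so $2(t_0-t)U^2\to1$. Hence $2(t_0-t)U_1^2\to1$ and $(t_0-t)U_2^2\to0$. By \eqref{U2}, $\partial_t\log U_2\ge(t_0-t)^{-1}$ near $t_0$. Therefore $U_2\gtrsim(t_0-t)^{-1}$, a contradiction.

The function $W=U_t-iU_x$ solves $W_t=(3U^2-1)W$ and vanishes at $t=0$. So $W=0$, and $U$ is a holomorphic extension of $Q$ to the first quadrant, with $\Im U<0$. By reflection, $\zeta\mapsto Q(\sqrt\zeta)$ extends holomorphically to $\C\setminus(-\infty,0]$. It is positive on $(0,\infty)$ and maps the upper half-plane into the lower one.

Every such function is a Stieltjes function \cite[Corollary 7.4]{SSV}. That is, it has the form $c_0+c_1/\zeta+\int_{(0,\infty)}(\zeta+r)^{-1}d\sigma_0(r)$ with $c_0,c_1\ge0$ and $\sigma_0\ge0$. Since $Q$ is bounded and vanishes at infinity, $c_0=c_1=0$. The substitution $r=\tau^2$ gives the formula, and the total mass of $\sigma$ is $\frac1\pi\int Q$.
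\end{proof}

\subsection{The linearized operator on the Fourier half-line}
In the rest of this section, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to the real space $L^2((0,\infty),d\xi)$. Let $K=\frac3{2\pi}\widehat{Q^2}$. Under the Fourier transform, the restrictions of $L$ to even and to odd functions become
\begin{align*}
L_ef&=(1+\xi)f-\int_0^\infty\big[K(\xi-\eta)+K(\xi+\eta)\big]f(\eta)\,d\eta,\\
L_of&=(1+\xi)f-\int_0^\infty\big[K(\xi-\eta)-K(\xi+\eta)\big]f(\eta)\,d\eta.
\end{align*}
We also introduce the Hankel operator
$$\Gamma f(\xi)=-2\int_0^\infty K'(\xi+\eta)f(\eta)\,d\eta .$$
Let $q=(\pi M_Q)^{-1/2}\hat Q$ on $[0,\infty)$. By Lemma \ref{known} and \eqref{Wein},
\begin{gather}
\|q\|^2=\la\xi q,q\ra=1,\qquad L_o\ge0,\qquad L_e\ge0\ \text{ on }q^\perp,\label{pos}\\
L_o(\xi q)=0,\qquad L_eq=-2(1+\xi)q,\qquad L_e(\xi q'+\tfrac12q)=q.\label{alg}
\end{gather}

Let $\mathcal C$ be the set of real $f\in C^1([0,\infty))$ such that $f$ and $f'$ decay faster than any power. The function $\chi=(1+\xi)q$ is a multiple of $\widehat{Q^3}$. Hence $q,q'\in\mathcal C$ and $\chi'(0)=0$, that is,
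\begin{equation}\label{q0}
q'(0)=-q(0).
\end{equation}

\begin{lemma}[Commutator identities]\label{comm}
For $f,g\in\mathcal C$ with $g(0)=0$, we have
\begin{align}
-2\la L_of,f'\ra&=f(0)^2+\|f\|^2-\la\Gamma f,f\ra,\label{c1}\\
-2\la L_eg,g'\ra&=\|g\|^2+\la\Gamma g,g\ra,\label{c2}\\
-2\la L_o(\xi f),f'\ra&\ge\la L_ef,f\ra+\la\xi f,f\ra,\label{c3}\\
-2\la L_e(\xi g),g'\ra&\ge\la L_og,g\ra+\la\xi g,g\ra.\label{c4}
\end{align}
If also $f(0)=0$, then
\begin{equation}\label{c5}
-\la L_of,g'\ra-\la L_eg,f'\ra=\la f,g\ra .
\end{equation}
\end{lemma}

\begin{proof}
Integrate by parts in $\xi$. The integral kernel of $L_o$ vanishes at $\xi=0$, and $K'(\xi-\eta)$ is antisymmetric. This gives \eqref{c1}, \eqref{c2} and \eqref{c5}.

Let $J=(\xi K)'$. After symmetrization, the differences between the two sides of \eqref{c3} and of \eqref{c4} are, respectively,
$$\iint[J(\xi-\eta)+J(\xi+\eta)]f(\xi)f(\eta),\qquad \iint[J(\xi-\eta)-J(\xi+\eta)]g(\xi)g(\eta).$$
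Both are nonnegative, because $2\pi J$ is the Fourier transform of $-6xQQ'\ge0$.
\end{proof}

\subsection{Quantitative estimates}
Set
$$m=\|\xi q\|^2,\qquad \ell=\tfrac12q(0)^2,\qquad S=\|q'\|^2,\qquad Z=q'+\big(\ell-\tfrac3{10}(\xi-1)\big)q .$$

\begin{proposition}\label{quant}
The following estimates hold.
\begin{enumerate}
\item $\la\Gamma f,f\ra\ge-\frac14\|f\|^2$ for all $f$.
\item $\la\Gamma f,f\ra\le\frac78\|f\|^2$ if $\la f,q'\ra=0$.
\item $\|Z\|^2+\frac1{12}S<\frac3{16}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Besides $\pi$, we use three tabulated constants. With $\Gamma_{\!E}$ denoting Euler's function, they are
$$\Gamma_{\!E}(\tfrac54)=0.906402\ldots,\quad\Gamma_{\!E}(\tfrac34)=1.225416\ldots,\quad\mathfrak g=\int_0^\infty\frac{e^{-\xi}}{1+\xi}\,d\xi=0.59634\ldots$$

\subsubsection*{\bf Step 1: The mass}
We test \eqref{GN} with
$$f=(1+x^2)^{-3/4}=\Gamma_{\!E}(\tfrac34)^{-1}\int_0^\infty t^{-1/4}e^{-t}e^{-tx^2}dt.$$
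We have $\int f^2=2$ and $\int f^4=3\pi/8$. Since $(De^{-tx^2},e^{-t'x^2})=2\sqrt{tt'}/(t+t')$, a Beta integral gives $(Df,f)=\frac43\Gamma_{\!E}(\frac54)^2/\Gamma_{\!E}(\frac34)^2$. Therefore
\begin{equation}\label{MQ}
M_Q\le\frac{128}{9\pi}\frac{\Gamma_{\!E}(5/4)^2}{\Gamma_{\!E}(3/4)^2}<2.477 .
\end{equation}

\subsubsection*{\bf Step 2: The moment $m$}
We have $\int (Q')^2=mM_Q$ and $\int Q^6=\int(DQ+Q)^2=(m+3)M_Q$. We argue as in \cite{N}. With $X=Q(0)^2$, the Cauchy--Schwarz inequality gives
$$\Big(\frac{\pi X^2}{8}\Big)^2=\Big(\int|Q'|Q^2\sqrt{X-Q^2}\Big)^2\le mM_Q^2\,(2X-m-3).$$
So $m+3\le 2X-\pi^2X^4/(64mM_Q^2)$. Maximizing over $X$ and using \eqref{MQ}, we get
$$\frac{(m+3)^3}{m}\le\frac{108M_Q^2}{\pi^2}<67.2 .$$
The left side increases for $m\ge\frac32$ and exceeds $67.5$ at $m=2.6$. Thus
\begin{equation}\label{m}
m<2.6 .
\end{equation}

\subsubsection*{\bf Step 3: The operator $\Gamma$}
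By Proposition \ref{Poisson} and the identity $\frac1{XY}=\int_0^1(tX+(1-t)Y)^{-2}dt$, the function $Q^2$ is a positive superposition of the functions $(x^2+\tau^2)^{-2}$. Hence
$$K(\xi)=\int(1+\tau|\xi|)e^{-\tau|\xi|}\,d\nu(\tau),$$
where $\nu\ge0$ has total mass $K(0)=3M_Q/(2\pi)<1.183$. Put $\phi_\tau^\pm=\tau^{1/2}(1\pm\sqrt2\tau\xi)e^{-\tau\xi}$. The kernel of $\Gamma$ is
$$\int2\tau^2(\xi+\eta)e^{-\tau(\xi+\eta)}d\nu=\frac1{\sqrt2}\int\big[\phi^+_\tau(\xi)\phi^+_\tau(\eta)-\phi^-_\tau(\xi)\phi^-_\tau(\eta)\big]d\nu .$$
Since $\|\phi_\tau^\pm\|^2/\sqrt2=(\sqrt2\pm1)/2$, we obtain
\begin{equation}\label{trace}
\Gamma=\Gamma_+-\Gamma_-,\qquad\Gamma_\pm\ge0,\qquad{\rm tr}\,\Gamma_+<1.43,\qquad{\rm tr}\,\Gamma_-<\tfrac14 .
\end{equation}
This proves (1).

\subsubsection*{\bf Step 4: Two bounds on $S$}
Differentiating $K*\hat Q=3\widehat{Q^3}$ gives
\begin{equation}\label{Lq'}
L_oq'=(1+\xi)q'-3\chi'=-2(1+\xi)q'-3q=-2\chi'-q .
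\end{equation}
With \eqref{q0}, this yields $-2\la L_oq',q''\ra=8\ell-8S$. By \eqref{c1},
\begin{equation}\label{Gq}
\la\Gamma q',q'\ra=9S-6\ell .
\end{equation}
The left side is at most $\frac32S$ by \eqref{trace}. Hence
\begin{equation}\label{Sa}
S\le\tfrac45\ell .
\end{equation}

Next, write
$$\Av[\varphi]=\int_0^\infty\varphi q^2\,d\xi,\qquad p=-\frac{q'}q,\qquad z=\frac1{1+\xi}.$$
Then $S=\Av[p^2]$. For smooth $\varphi$ of polynomial growth, integration by parts gives
\begin{equation}\label{ibp}
\Av[p\varphi]=\ell\varphi(0)+\tfrac12\Av[\varphi'].
\end{equation}
By Proposition \ref{Poisson}, $q$ is log-convex, so $p\le p(0)=1$. Also, $\chi$ is a multiple of $\hat Q*\hat Q*\hat Q$, a convolution of symmetric decreasing functions. So $\chi'\le0$, which means $p\ge z$. Expanding $\Av[(p-z)(1-p)]\ge0$ with \eqref{ibp}, we find
$$S\le2\ell-\Av[z+\tfrac12z^2].$$
By Proposition \ref{Poisson} and \eqref{pos}, $q^2=\int\tau^{-1}e^{-\xi/\tau}d\varpi(\tau)$ for a probability measure $\varpi$ of mean $1$. The function $\varphi=z+\frac12z^2$ is convex, so Jensen's inequality gives
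$$\Av[\varphi]=\iint\varphi(\tau\xi)e^{-\xi}\,d\xi\,d\varpi(\tau)\ge\int_0^\infty\varphi(\xi) e^{-\xi}\,d\xi=\frac{1+\mathfrak g}2 .$$
Therefore
\begin{equation}\label{Sb}
S\le2\ell-0.798 .
\end{equation}

\subsubsection*{\bf Step 5: Proof of (3)}
Adding $\frac7{36}$ times \eqref{Sa} and $\frac89$ times \eqref{Sb} gives $\frac{13}{12}S\le\frac{29}{15}\ell-0.709$. By \eqref{ibp} and \eqref{m},
$$\|Z\|^2=S-\ell^2-\tfrac35(\ell-\tfrac12)+\tfrac9{100}(m-1)\le S-\ell^2-\tfrac35\ell+0.444 .$$
Hence
$$\|Z\|^2+\tfrac1{12}S\le\tfrac43\ell-\ell^2-0.265\le\tfrac49-0.265<0.18<\tfrac3{16}.$$

\subsubsection*{\bf Step 6: Proof of (2)}
It suffices to show that
\begin{equation}\label{goal}
\la\Gamma_+q',q'\ra\ge0.555\,S .
\end{equation}
Indeed, a unit vector $f\perp q'$ then satisfies $\la\Gamma f,f\ra\le\la\Gamma_+f,f\ra\le{\rm tr}\,\Gamma_+-0.555<\frac78$.

Suppose that \eqref{goal} fails. Then $9S-6\ell<0.555S$ by \eqref{Gq}. Since $\ell^2=\Av[p]^2\le S$, it follows that
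$$\ell<0.711,\qquad S<0.505 .$$
Let $d=p-z\ge0$. From \eqref{ibp} and $\Av[\xi]=1$,
$$\Av[(1+\xi)d]=\ell-\tfrac12,\qquad\Av[\xi(1+\xi)d]=\tfrac12,\qquad 9S-6\ell=\Av[12zd+9d^2].$$
The Cauchy--Schwarz inequality now gives
\begin{gather*}
\Av[d]^2\le\Av[zd]\,\Av[(1+\xi)d]\le\frac{0.555\cdot0.505}{12}\cdot0.211<(0.071)^2,\\
\Av[\xi(1+\xi)d^2]\ge\frac1{4(1+m)}>0.069 .
\end{gather*}
Set $f_1=-q'$ and $f_2=\xi q$, so that $\|f_1\|^2=S$, $\|f_2\|^2=m$ and $\la f_1,f_2\ra=\frac12$. By \eqref{alg} and \eqref{c1}, $\la\Gamma f_2,f_2\ra=m$. Note that $\chi'=-(1+\xi)dq$ and $f_2'=(z-\xi d)q$. Polarizing \eqref{c1} and using \eqref{Lq'}, we get
$$\la\Gamma f_1,f_2\ra=1+2\la\chi',f_2'\ra=1+2\Av[\xi(1+\xi)d^2]-2\Av[d]>0.99 .$$
Let $f_3=2f_1-0.3f_2$. Then $\|f_3-f_2\|^2=4S-2.6+1.69m<3.82$, and by \eqref{trace},
$$\la\Gamma_-f_3,f_2\ra\ge-\tfrac14\la\Gamma_-(f_3-f_2),f_3-f_2\ra>-0.24 .$$
Finally, the positivity of $\Gamma_+$ on $f_1-0.3f_2$ gives
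$$\la\Gamma_+f_1,f_1\ra\ge0.3\big(\la\Gamma f_3,f_2\ra+\la\Gamma_-f_3,f_2\ra\big)>0.3\,(1.98-0.78-0.24)=0.288 .$$
This exceeds $0.555\cdot0.505$, a contradiction. So \eqref{goal} holds.
\end{proof}

Theorem \ref{T3} is deduced from Lemma \ref{comm} and Proposition \ref{quant} in Appendix \ref{AB}.

\section{Modulation theory}

\subsection{Geometrical decomposition}
The following statement is standard.

\begin{proposition}\label{GD}
Let $\alpha_0$ be small. Let $u$ be a solution with $0\le\alpha<\alpha_0$, and assume that $E_0\le\alpha_0\|D^{1/2}u(t)\|^2$ on an interval $I$. After possibly replacing $u$ by $-u$, there are $C^1$ functions $\lambda>0$ and $x$ on $I$ such that
$$\e(t,y)=\lambda^{1/2}(t)\,u\big(t,\lambda(t)y+x(t)\big)-Q(y)$$
satisfies
\begin{equation}\label{tube}
(\e,\Lambda Q)=(\e,Q')=0,\qquad\|\e\|_{H^{1/2}}\le\delta,
\end{equation}
with $\delta=\delta(\alpha_0)$.
\end{proposition}

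\begin{proof}
The assumptions make $u(t)$ an almost optimizer of \eqref{GN}. By concentration compactness and the uniqueness theorem of \cite{FL}, it is close to $\pm Q$ modulo scaling and translation; see \cite[Lemma 9]{KMR} and \cite[Lemma 3.1]{Lan}. The sign is constant by continuity. The implicit function theorem gives the orthogonality conditions, since $(\Lambda Q,Q')=0$. The parameters are $C^1$ because $u\in C^1(I;H^{-3/2})$.
\end{proof}

\subsection{Modulation estimates}
We define
$$\frac{ds}{dt}=\frac1{\lambda^2},\qquad a=\frac{\lambda_s}\lambda,\qquad b=\frac{x_s}\lambda-1,\qquad\N=\|\rho\e\| .$$
In the sense of distributions,
\begin{equation}\label{eps}
\e_s=(L\e)_y+a\Lambda Q+bQ'+G,\qquad G=a\Lambda\e+b\e_y-(3Q\e^2+\e^3)_y .
\end{equation}

\begin{proposition}\label{mod}
Assume \eqref{tube} with $\delta$ small. Then
\begin{gather}
|a|+|b|\lesssim\N,\label{ab}\\
\tfrac14\|D^{1/2}\e\|^2-\lambda E_0\le C\N,\label{en}\\
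\|\e\|_{H^{1/2}}^2\lesssim|\alpha|+\lambda\max(E_0,0).\label{size}
\end{gather}
\end{proposition}

\begin{proof}
Pair \eqref{eps} with $Y=\Lambda Q$ and with $Y=Q'$. The functions $LY'$, $\Lambda Y$ and $Y'$ belong to $\rho L^2$; for the first one, recall that $[D,y]$ is the Hilbert transform. Also $\int\rho|\e|^3\le\N\|\e\|_{L^4}^2\lesssim\delta^2\N$. Thus $|a|+|b|\lesssim\N+\delta(|a|+|b|)$, which gives \eqref{ab}.

The conservation laws read
\begin{align}
\alpha&=2(\e,Q)+\|\e\|^2,\label{mass}\\
\lambda E_0&=-(\e,Q)+\frac12\|D^{1/2}\e\|^2-\frac32\int Q^2\e^2-\int Q\e^3-\frac14\int\e^4.\nonumber
\end{align}
By \eqref{GN}, $\int\e^4\lesssim\delta^2\|D^{1/2}\e\|^2$. The terms containing $Q$ are $O(\N)$, so \eqref{en} follows. The two identities also give
$$(L\e,\e)=\alpha+2\lambda E_0+O(\|\e\|_{H^{1/2}}^3),\qquad(\e,Q)^2\lesssim\alpha^2+\|\e\|^4.$$
Now Lemma \ref{known}(3) implies \eqref{size}.
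\end{proof}

\section{The local virial argument}

The aim of this section is the following estimate.

\begin{proposition}[Local virial estimate]\label{LV}
There is a universal $\delta_0>0$ such that, if \eqref{tube} holds on $[s_1,s_2]$ with $\delta\le\delta_0$, then
$$\int_{s_1}^{s_2}\|\rho\e(s)\|_{H^{1/2}}^2\,ds\lesssim\|\e(s_1)\|^2+\|\e(s_2)\|^2 .$$
\end{proposition}

\subsection{The virial identity at a large scale}
Let $\mathcal T_\Psi(f)=-2(\Psi f,Df')$. The next lemma is of the type found in \cite{KM,KMR}. We prove it in Appendix \ref{AA}.

\begin{lemma}\label{kato}
For all $A>0$ and all real $f\in H^2$,
\begin{gather}
\big|\mathcal T_{\Phi_A}(f)-2\|D^{1/2}(\rho_Af)\|^2\big|\lesssim A^{-1}\|\rho_Af\|^2,\label{k1}\\
|\mathcal T_{\rho_A^2}(f)|\lesssim A^{-1}\|D^{1/2}f\|^2+A^{-2}\|f\|^2.\label{k2}
\end{gather}
In particular, both forms extend continuously to $H^{1/2}$.
\end{lemma}

Let $\Psi(s,y)$ be one of the weights $\Phi_A(y)$, $\rho^2(y)$ or $\rho_A^2(\lambda(s) y+x(s))$. From \eqref{eps},
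\begin{equation}\label{vir}
\frac d{ds}\int\Psi\e^2=-\mathcal T_\Psi(\e)+\int\big[\Psi_s-(1+b+ay)\Psi_y\big]\e^2+\frac32\int\Psi_y\e^4+\mathcal R_\Psi,
\end{equation}
where
$$\mathcal R_\Psi=3\int(\Psi_yQ^2-2\Psi QQ')\e^2+\int(4\Psi_yQ-2\Psi Q')\e^3+2(\Psi\e,a\Lambda Q+bQ').$$
For $H^\infty$ solutions this is an integration by parts. All the terms are continuous on $H^{1/2}$. So the identity extends to $H^{1/2}$ solutions by approximating the data and using \cite{KT}.

\begin{lemma}\label{large}
There are universal constants $A_0\ge1$ and $C_0$ such that, if $A\ge A_0$ and \eqref{tube} holds on $[s_1,s_2]$ with $\delta\le1/A$, then
$$\int_{s_1}^{s_2}\|\rho_A\e\|_{H^{1/2}}^2\,ds\le C_0\int_{s_1}^{s_2}\N^2\,ds+C_0A\big(\|\e(s_1)\|^2+\|\e(s_2)\|^2\big).$$
\end{lemma}

\begin{proof}
Take $\Psi=\Phi_A$ in \eqref{vir}. Uniformly in $A\ge1$, we have $|y|\rho_A\le A$, $|\Phi_A|\lesssim|y|\rho_A$ and $\rho\le\rho_A$. By \eqref{ab} and $y\Lambda Q\in L^2$,
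$$\Big|a\int y\rho_A^2\e^2\Big|+|(\Phi_A\e,a\Lambda Q+bQ')|\lesssim(A\delta+1)\N\|\rho_A\e\| .$$
The first integral in $\mathcal R_{\Phi_A}$ is $O(\N^2)$. The cubic and quartic terms are bounded by
$$C\big(\|\e\|+\|\e\|_{L^4}^2\big)\|\rho_A\e\|_{L^4}^2\lesssim\delta\|\rho_A\e\|_{H^{1/2}}^2.$$
Using \eqref{k1} and $|b|\lesssim\delta$, we get for $A_0$ large
$$\frac d{ds}\int\Phi_A\e^2\le-\frac12\|\rho_A\e\|_{H^{1/2}}^2+C\N^2,$$
with $C$ independent of $A$. We integrate and use $|\Phi_A|\le\pi A/2$.
\end{proof}

\subsection{A resolvent estimate}

\begin{lemma}\label{liou}
Let $\mathcal E={\rm span}_\C\{\Lambda Q,Q'\}$ and $\mu\in\R$. If $f\in L^2$ and $(Lf)'-i\mu f\in\mathcal E$, then $f\in\mathcal E$.
\end{lemma}

\begin{proof}
The operator $\partial_yL$ is nilpotent on $\mathcal E$. If $\mu\ne0$, we can therefore subtract an element of $\mathcal E$ from $f$ so that $(Lf)'=i\mu f$. Then Theorem \ref{T3} applies.

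Let $\mu=0$ and $(Lf)'=c_1\Lambda Q+c_2Q'$. Since $Lf\in H^{-1}$ and $(Lf)'\in L^2$, we have $Lf\in H^1$. As $\int\Lambda Q=-\frac12\int Q\ne0$, this forces $c_1=0$. Then $Lf=c_2Q$, so $f+c_2\Lambda Q\in\ker L$.
\end{proof}

We use the weak Hilbert norm $\|g\|_*=\|\rho^2g\|_{H^{-2}}$.

\begin{lemma}\label{res}
For every $\eta>0$ there is $A\ge A_0$ such that
$$\|\rho f\|\le\eta\|\rho_Af\|_{H^{1/2}}+\frac{A}{1+|\mu|}\big\|(Lf)'-i\mu f+g\big\|_*$$
for all $\mu\in\R$, $g\in\mathcal E$ and $f\in H^{1/2}(\R;\C)$ with $f\perp\mathcal E$.
\end{lemma}

\begin{proof}
Otherwise, for all large integers $n$, there are $f_n\perp\mathcal E$, $\mu_n\in\R$ and $g_n\in\mathcal E$ with
$$\|\rho f_n\|=1,\qquad\|\rho_nf_n\|_{H^{1/2}}\le\eta^{-1},\qquad\|(Lf_n)'-i\mu_nf_n+g_n\|_*\le\frac{1+|\mu_n|}n .$$
Along a subsequence, $\rho_nf_n\rightharpoonup f$ in $H^{1/2}$. Multiplication by $\rho$ is compact from $H^{1/2}$ to $L^2$, and $|\rho/\rho_n-\rho|\le1/n$. Hence $\rho f_n\to\rho f$ in $L^2$. In particular, $f\ne0$ and $f\perp\mathcal E$.

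If $\zeta$ is a Schwartz function with $\zeta\perp\mathcal E$, then $L\zeta'\in\rho L^2$ and
$$(f_n,L\zeta')+i\mu_n(f_n,\zeta)=o(1+|\mu_n|).$$
Such functions are dense in $\mathcal E^\perp$, so one of them has $(f,\zeta)\ne0$. This shows that $\mu_n$ is bounded, and we may assume $\mu_n\to\mu$. In the limit, the distribution $(Lf)'-i\mu f$ annihilates all these $\zeta$, so it belongs to $\mathcal E$. Since $f\in L^2$, Lemma \ref{liou} gives $f\in\mathcal E$. Thus $f=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{LV}}
Fix $\eta$ with $8\eta^2C_0=1$. Let $A$ be given by Lemma \ref{res}, and assume $\delta\le1/A$. Put $B=\|\e(s_1)\|^2+\|\e(s_2)\|^2$. For a function $F$ of $s$, write $F^\sharp(\mu)=\int_{s_1}^{s_2}e^{-i\mu s}F(s)\,ds$. Then $\e^\sharp\perp\mathcal E$, and by \eqref{eps},
$$(L\e^\sharp)'-i\mu\e^\sharp+a^\sharp\Lambda Q+b^\sharp Q'=\big[e^{-i\mu s}\e\big]_{s_1}^{s_2}-G^\sharp .$$
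By \eqref{ab} and the embedding $L^1\subset H^{-1}$,
$$\|G\|_*\lesssim(|a|+|b|)\|\e\|+\int\rho^2(\e^2+|\e|^3)\lesssim\delta\N .$$
Apply Lemma \ref{res} to $\e^\sharp(\mu)$, square, and integrate in $\mu$. The boundary term is integrable thanks to the factor $(1+|\mu|)^{-2}$. Plancherel's theorem and Lemma \ref{large} give
\begin{align*}
\int_{s_1}^{s_2}\N^2&\le2\eta^2\int_{s_1}^{s_2}\|\rho_A\e\|_{H^{1/2}}^2+CA^2\Big(B+\delta^2\int_{s_1}^{s_2}\N^2\Big)\\
&\le\Big(\frac14+CA^2\delta^2\Big)\int_{s_1}^{s_2}\N^2+CA^2B .
\end{align*}
Since $A$ is now a universal constant, we obtain $\int_{s_1}^{s_2}\N^2\lesssim B$ for $\delta$ small. We conclude by applying Lemma \ref{large} again, as multiplication by $\rho/\rho_A$ is bounded on $H^{1/2}$.\qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}

We fix $\alpha_0$ so small that $\delta(\alpha_0)\le\delta_0$. In the original variables, the radiation is
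$$\tu(t,x)=\frac1{\lambda^{1/2}(t)}\,\e\Big(t,\frac{x-x(t)}{\lambda(t)}\Big).$$

\subsection{Asymptotic stability}

\begin{lemma}\label{AS}
Assume \eqref{tube} on $[t_0,T)$, where $T\le\infty$ is the maximal time and $\delta\le\delta_0$. Then
\begin{equation}\label{main}
\int_{s(t_0)}^{s(T)}\|\rho\e\|_{H^{1/2}}^2\,ds+\int_{t_0}^T\lambda_t^2\,dt\lesssim\sup_{[t_0,T)}\|\e\|^2 .
\end{equation}
Moreover $s(T)=\infty$, and $\N\to0$ and $\|\tu\|^2\to\alpha$ as $t\to T$.
\end{lemma}

\begin{proof}
Since $\lambda_t^2\,dt=a^2\,ds$, \eqref{main} follows from Proposition \ref{LV} and \eqref{ab}. If $T=\infty$, it gives $\lambda(t)\le\lambda(t_0)+C\sqrt t$. If $T<\infty$, then $\lambda\to0$ by \eqref{crit}, and so
\begin{equation}\label{lam}
\lambda^2(t)\le(T-t)\int_t^T\lambda_t^2=o(T-t).
\end{equation}
In both cases $\int^T\lambda^{-2}dt=\infty$.

By \eqref{vir} with $\Psi=\rho^2$ and \eqref{k2}, the function $\N^2$ is Lipschitz in $s$. It is also integrable, so it tends to $0$. Then $(\e,Q)\to0$, and \eqref{mass} gives the last claim.
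\end{proof}

\subsection{Negative energy}
If $E_0\le0$ and $0<\alpha<\alpha_0$, then Proposition \ref{GD} applies on $[0,T)$. By \eqref{size}, $\|\e\|^2\lesssim\alpha$. By \eqref{en},
$$|E_0|+\|D^{1/2}\tu\|^2\lesssim\N/\lambda .$$
We square this and integrate, using $dt=\lambda^2ds$ and \eqref{main}:
\begin{equation}\label{key}
\int_0^T\big(E_0^2+\|D^{1/2}\tu(t)\|^4\big)\,dt\lesssim\alpha .
\end{equation}
For $E_0<0$, this proves \eqref{life}.

For $u_0=(1+\eta)Q$ with small $\eta>0$, we have $\lambda(0)\sim1$ and $\alpha\sim|E_0|\sim\eta$. So \eqref{life} gives $T\lesssim\eta^{-1}$, while \eqref{main} and \eqref{lam} give $T\gtrsim\eta^{-1}$. This is the sharpness claimed in the introduction.

\subsection{Zero energy}
Let $E_0=0$ and $0<\alpha<\alpha_0$, and suppose that $T=\infty$. We show that the radiation spreads too slowly to be compatible with \eqref{key}.

Let $t_0$ and $\kappa$ be large constants. For $t\gg t_0$, put $R=\kappa\sqrt t$. Then $\lambda\le R$ on $[t_0,t]$. We use \eqref{vir} on this interval with $\Psi=\rho_R^2(\lambda(s) y+x(s))$. The second term on its right side vanishes. Since $|\Psi|+|\Psi_y|\lesssim1$, we also have $|\mathcal R_\Psi|\lesssim\|\rho\e\|_{H^{1/2}}^2$. We write the two remaining terms in the original variables and apply \eqref{k2} and \eqref{GN}:
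$$\Big|\int\rho_R^2\big(\tu^2(t)-\tu^2(t_0)\big)\Big|\lesssim\int_{s(t_0)}^\infty\|\rho\e\|_{H^{1/2}}^2\,ds+\frac1R\int_{t_0}^t\|D^{1/2}\tu\|^2\,dt'+\frac t{R^2}.$$
By \eqref{key}, the last two terms are $O(\kappa^{-1})$.

By Lemma \ref{AS}, we can fix $t_0$ and $\kappa$ so that the left side is at most $\alpha/4$ and $\|\tu(t_0)\|^2>3\alpha/4$. For all large $t$, we then have
$$\frac\alpha2\le\int\rho_R^2\tu^2(t)\lesssim R^{1/2}\|\tu(t)\|_{L^4}^2\lesssim R^{1/2}\|D^{1/2}\tu(t)\| .$$
Thus $\|D^{1/2}\tu(t)\|^4\gtrsim\alpha^4/(\kappa^2t)$, which contradicts \eqref{key}.

Hence $T<\infty$ whenever $E_0\le0$. Applying this to $u(-t,-x)$ completes the proof of Theorem \ref{T1}.

\subsection{The profile and the blow-up rate}
Let $u$ be as in Theorem \ref{T2}. Then $\alpha\ge0$ by \eqref{GN}. By \eqref{crit}, Proposition \ref{GD} applies on some interval $[t_0,T)$. Lemma \ref{AS} and \eqref{en} give $\N+\|D^{1/2}\e\|\to0$, which is (1). In particular,
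$$\lambda(t)\|D^{1/2}u(t)\|^2\to M_Q .$$
So \eqref{rate} follows from \eqref{lam} and Hardy's inequality
$$\int_{t_0}^T\frac{\lambda^2}{(T-t)^2}\,dt\le4\int_{t_0}^T\lambda_t^2\,dt .$$

If $\alpha=0$, then $E_0>0$ and $\|\e\|\to0$. Proposition \ref{LV} with $s_2\to\infty$, together with \eqref{size}, gives $\int_t^T\lambda_t^2\lesssim\lambda(t)E_0$. By \eqref{lam}, $\lambda(t)\lesssim E_0(T-t)$. This proves (3).

\subsection{Strong convergence of the radiation}
It remains to prove (2). As in \eqref{key}, estimate \eqref{en} gives $\int_{t_0}^T\|D^{1/2}\tu\|^4dt<\infty$. So there are times $t_n\to T$ with $(T-t_n)\|D^{1/2}\tu(t_n)\|^4\to0$. Put $N_n=(T-t_n)^{-1/2}$ and consider the free waves
$$v_n(t)=e^{(t-t_n)\partial_xD}\,\mathbf 1_{\{D\le N_n\}}\tu(t_n),\qquad w_n(s,y)=\lambda^{1/2}v_n\big(t,\lambda y+x(t)\big).$$
Then
\begin{equation}\label{init}
\|\tu(t_n)-v_n(t_n)\|^2\le N_n^{-1}\|D^{1/2}\tu(t_n)\|^2\to0 .
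\end{equation}

The function $w_n$ satisfies \eqref{vir} without the last two terms. Taking $\Psi=\Phi_{A_0}$ and arguing as in Lemma \ref{large}, we obtain
$$\frac d{ds}\int\Phi_{A_0}w_n^2\le-\frac12\|\rho_{A_0}w_n\|^2+Ca^2,\qquad\text{so}\qquad\int_{s(t_n)}^\infty\|\rho w_n\|^2\,ds\lesssim1 .$$
For large $n$, \eqref{lam} gives $\lambda N_n\le1$ on $[t_n,T)$. So $\hat w_n$ is supported in $[-1,1]$, and $\partial_yw_n$ is the convolution of $w_n$ with a fixed Schwartz function. Hence $\|\rho\,\partial_yw_n\|_{L^\infty}\lesssim\|\rho w_n\|$.

From \eqref{eps},
$$\frac d{dt}(\tu,v_n)=(\tu^3,\partial_xv_n)+\frac1{\lambda^2}\Big[(3Q^2\e+3Q\e^2,\partial_yw_n)+(a\Lambda Q+bQ',w_n)\Big].$$
The bracket is $O(\N\|\rho w_n\|)$. Its contribution on $[t_n,T)$ is therefore at most $C(\int_{s(t_n)}^\infty\N^2ds)^{1/2}$, which tends to $0$. For the first term, \eqref{GN} and the inequalities of Bernstein and H\"older give
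$$\int_{t_n}^T\|\tu\|_{L^4}^3\|\partial_xv_n\|_{L^4}\,dt\lesssim N_n^{5/4}(T-t_n)^{5/8}\Big(\int_{t_n}^T\|D^{1/2}\tu\|^4dt\Big)^{3/8}\to0 .$$

Together with \eqref{init} and Lemma \ref{AS}, this shows that $(\tu,v_n)$, $\|\tu\|^2$ and $\|v_n\|^2$ all tend to $\alpha$ as $n\to\infty$, uniformly on $[t_n,T)$. Hence
$$\sup_{t_n\le t<T}\|\tu(t)-v_n(t)\|\to0 .$$
Each $v_n(t)$ converges in $L^2$ as $t\to T$. So $\tu(t)$ is Cauchy in $L^2$, and its limit $u^*$ has mass $\alpha$. This completes the proof of Theorem \ref{T2}.

\appendix

\section{Proof of the commutator estimates}\label{AA}

We prove Lemma \ref{kato}. By scaling and density, we may take $A=1$ and $f\in C_c^\infty$. Note that $\mathcal T_\Psi(f)=([\partial D,\Psi]f,f)$.

Let $H$ be the Hilbert transform, so that $\partial D=\partial H\partial$. Since $\Phi_1'=\rho^2$,
$$[\partial D,\Phi_1]-2\rho D\rho=[[D,\rho],\rho]+\partial[H,\Phi_1]\partial .$$
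The right side has the kernel
$$k(x,y)=\frac{2}{\pi(x-y)^2}\Big(\rho(x)\rho(y)-\frac{\arctan x-\arctan y}{x-y}\Big).$$
Put $\omega=\arctan x-\arctan y$. Then $\sin\omega=(x-y)\rho(x)\rho(y)$, and
$$\frac{|k(x,y)|}{\rho(x)\rho(y)}=\frac2\pi\rho^2(x)\rho^2(y)\frac{\omega-\sin\omega}{\sin^3\omega}.$$
If $|\omega|\le\pi/2$, this is $O(\rho^2(x)\rho^2(y))$, a Hilbert--Schmidt kernel. If $|\omega|>\pi/2$, then $xy<-1$, so $|x-y|=|x|+|y|\ge2$. The expression is then $O((|x|+|y|)^{-1})$, which is the kernel of a bounded operator on $L^2$ by Hilbert's inequality. This proves \eqref{k1}.

For \eqref{k2}, we use $\widehat{\rho^2}(\xi)=\pi e^{-|\xi|}$ and
$$\big|\xi|\xi|-\eta|\eta|\big|\le|\xi-\eta|(|\xi|+|\eta|)\le2|\xi-\eta|\,|\xi\eta|^{1/2}+|\xi-\eta|^2 .$$
The estimate follows from Plancherel's theorem and Young's inequality.\qed

\section{Proof of the spectral property}\label{AB}

We prove Theorem \ref{T3}, using the notation of Section \ref{S2}. After complex conjugation, we may assume $\mu=k^2$ with $k>0$.

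\subsection{Reduction to the half-line}
The equation $(Lf)'=i\mu f$ gains one derivative at each iteration, so $f\in H^\infty$. Let $w=\widehat{Lf}\in L^2$. Then $\mu\hat f=\xi w$, and
\begin{equation}\label{weq}
\big(\xi(1+|\xi|)-\mu\big)w=K*(\xi w)\quad\text{on }\R .
\end{equation}
The right side is a multiple of $\widehat{Q^2f}$. It is therefore $C^3$, and it decays rapidly together with its first three derivatives. The factor on the left has a single zero, which is simple and positive. Since $w\in L^2$, the right side vanishes there. It follows that $w$ is $C^1$, and that $w$ and $w'$ decay rapidly. The coefficients of \eqref{weq} are real, so it suffices to show that every real solution with these properties is zero.

For $\xi\ge0$, write $w(\pm\xi)=cq+r\pm h$ with $c\in\R$ and $\la r,q\ra=0$. Then $r,h\in\mathcal C$ and $h(0)=0$. With $\theta=c\mu$, equation \eqref{weq} becomes
\begin{equation}\label{sys}
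L_o(\xi r)=\mu h,\qquad L_e(\xi h)=\mu r+\theta q .
\end{equation}
Pair the first equation with $\xi q$, and the second with $q$ and with $\xi q'+\frac12q$. By \eqref{alg},
\begin{equation}\label{orth}
\la\xi h,q\ra=0,\qquad\theta=-2\la\xi h,\xi q\ra,\qquad\la\xi r,q'\ra=0 .
\end{equation}

\subsection{Three virial relations}
Add \eqref{c1} for $\xi r$ and \eqref{c2} for $\xi h$, and insert \eqref{sys}. After an integration by parts,
$$\la(1-\Gamma)\xi r,\xi r\ra+\la(1+\Gamma)\xi h,\xi h\ra=-2\mu\la r,h\ra+2\theta\la\xi h,q'\ra .$$
Since $\xi r\perp q'$, parts (1) and (2) of Proposition \ref{quant} give
\begin{equation}\label{V1}
\tfrac18\|\xi r\|^2+\tfrac34\|\xi h\|^2+2\mu\la r,h\ra\le2\theta\la\xi h,q'\ra .
\end{equation}
In the same way, \eqref{c5} for $\xi r$ and $\xi h$, together with \eqref{orth}, gives
\begin{equation}\label{V2}
2\la\xi r,\xi h\ra+\mu\big(\|r\|^2+\|h\|^2\big)=0 .
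\end{equation}
Next, \eqref{c3} for $r$ and \eqref{c4} for $h$ give
$$\la L_er,r\ra+\la L_oh,h\ra+\la\xi r,r\ra+\la\xi h,h\ra\le2\theta\la h,q'\ra .$$
For $\tau\in\R$ we have $r-\tau\xi h\perp q$. By \eqref{pos}, the form of $L_e$ is nonnegative at $r-\tau\xi h$, and that of $L_o$ is nonnegative at $h-\tau\xi r$. Expanding these with \eqref{sys}, we get
$$\la L_er,r\ra+\la L_oh,h\ra\ge2\tau\mu\big(\|r\|^2+\|h\|^2\big)-2\tau^2\mu\la\xi r,h\ra .$$
The choice $\tau=12/(5k)$ yields
\begin{equation}\label{V3}
\tfrac{24}5k\big(\|r\|^2+\|h\|^2\big)-\tfrac{288}{25}\la\xi r,h\ra+\la\xi r,r\ra+\la\xi h,h\ra\le2\theta\la h,q'\ra .
\end{equation}

\subsection{End of the proof}
We add \eqref{V1}, $\frac18$ times \eqref{V2} and $\frac k4$ times \eqref{V3}. By \eqref{orth}, $2\theta\la\xi h,q'\ra=2\theta\la\xi h,Z\ra-\frac3{10}\theta^2$. The result is
\begin{equation}\label{sum}
\begin{split}
\frac58\|\xi h\|^2&+\frac12\int_0^\infty\big[d_+(r+h)^2+d_-(r-h)^2\big]\,d\xi\\
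&\le2\theta\la\xi h,Z\ra+\frac{k\theta}2\la h,q'\ra-\frac3{10}\theta^2,
\end{split}
\end{equation}
where
$$d_+=\frac{93}{40}k^2-\frac{119}{100}k\xi+\frac{\xi^2}4\ge\frac9{10}k^2,\qquad d_-=\frac{13}{40}k^2+\frac{169}{100}k\xi\ge\frac{13}{40}k^2 .$$
Since $(r+h)-(r-h)=2h$, the Cauchy--Schwarz inequality gives
$$\frac12\big[d_+(r+h)^2+d_-(r-h)^2\big]\ge\frac{2h^2}{d_+^{-1}+d_-^{-1}}\ge\frac{15}{32}k^2h^2 .$$
On the other hand,
\begin{gather*}
2\theta\la\xi h,Z\ra\le\frac58\|\xi h\|^2+\frac85\theta^2\|Z\|^2,\\
\frac{k\theta}2\la h,q'\ra\le\frac{15}{32}k^2\|h\|^2+\frac2{15}\theta^2S .
\end{gather*}
Inserting these three bounds in \eqref{sum}, we find
$$0\le\theta^2\Big(\|Z\|^2+\frac S{12}-\frac3{16}\Big).$$
By Proposition \ref{quant}(3), $\theta=0$. Then \eqref{sum} gives $r=h=0$. Hence $w=0$ and $f=0$.\qed

\end{document}
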